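\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sG}{\mathsf G}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BK}{\mathbb K}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
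\newcommand{\BZ}{\mathbb Z}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pair}[1]{\langle #1\rangle}

\title{Graded commutativity of derived spherical Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the derived spherical Hecke algebra of an unramified group over a non-archimedean local field is graded commutative, for every coefficient ring in which the residue characteristic is invertible. We also show that this algebra depends only on the group over the residue field, and that it is a retract of the Hochschild cohomology of the Hecke algebra of the first congruence subgroup.
\end{abstract}

\maketitle

\section{Introduction}

The commutativity of the spherical Hecke algebra is one of the basic facts in the theory of automorphic forms. It allows one to speak of Hecke eigensystems, and it is the first step towards unramified parameters and $L$-factors. In \cite{V}, Venkatesh introduced a derived version of this algebra, which acts on the cohomology of arithmetic groups and raises degrees. It is used to explain why one eigensystem occurs in several degrees (see \cite{V,GV,HV}), and it is expected to have a description in terms of Langlands parameters (see \cite{Fe,Z2}). One would therefore like to know whether commutativity survives in the derived setting.

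Let $F$ be a non-archimedean local field with ring of integers $\cO$ and residue field $k$, of order $q$ and characteristic $p$. Let $\cG$ be a reductive group scheme over $\cO$ with connected fibres, and put $G=\cG(F)$ and $K=\cG(\cO)$. For a commutative ring $\Lambda$, the derived spherical Hecke algebra is
\[
\cH^*=\Ext_G^*(\Lambda[G/K],\Lambda[G/K])=\bigoplus_{g\in K\backslash G/K}H^*(K\cap gKg^{-1},\Lambda).
\]
Here $\Ext$ is taken in smooth representations, and the product is the Yoneda product.

Venkatesh \cite{V} proved a derived Satake isomorphism when $G$ is split, $\Lambda=\BZ/\ell^r$, $\ell^r$ divides $q-1$, and $\ell$ does not divide the order of the Weyl group. Under these hypotheses $\cH^*$ is graded commutative, and the general case was left open. Gehrmann \cite{Ge} then adapted Gelfand's trick to split groups, and obtained graded commutativity under assumptions on $\Lambda$. Zhu's work on the categorical Langlands correspondence \cite{Z3} gives a spectral approach to $\cH^*$, which for modular coefficients requires $\ell$ to be large with respect to $G$. Our main result needs no restriction on the group or on the prime $\ell\neq p$.

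\begin{thmA}[Theorem \ref{thm:main}]
If $p$ is invertible in $\Lambda$, then $\cH^*$ is graded commutative.
\end{thmA}

Thus $G$ need not be split, $F$ may have any characteristic, and $\Lambda$ may be $\BZ[1/p]$ or $\BZ/\ell^r$ for any $\ell\ne p$, including $\ell=2$ and the torsion primes of $G$. The theorem becomes false if $p$ is not invertible, or if hyperspecial subgroups are replaced by special maximal compact subgroups (Remark \ref{rmk:sharp}).

We first prove Theorem A in positive characteristic. To reach $p$-adic fields, we use the Hecke algebra $\cA$ of the first congruence subgroup $K^+$ of $K$. Let $\sG$ be the special fibre of $\cG$.

\begin{thmB}[Theorem \ref{thm:change}]
If $p$ is invertible in $\Lambda$, then the algebra $\cA$ together with its subalgebra $\Lambda[K/K^+]$ depends only on $\sG$, and not on $F$. The same is true of $\cH^*$, and of a differential graded algebra that computes it.
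\end{thmB}

For split groups and sufficiently close fields, the statement about $\cA$ is a case of Kazhdan's isomorphism \cite{Ka}; see \cite{Ga} for Iwahori congruence subgroups. We need it for fields that only share their residue field, so we include a proof. Our last result strengthens Theorem A: every derived spherical operator comes from the derived centre of $\cA$.

\begin{thmC}[Theorem \ref{thm:centre}]
If $p$ is invertible in $\Lambda$, then the natural homomorphism $\HH^*(\cA)\to\cH^*$ from Hochschild cohomology is surjective, and it has a section that is a homomorphism of graded algebras.
\end{thmC}

The method is modelled on the form of the Gelfand--Kazhdan argument that Liu and Zhang \cite{LZ} used for Fourier--Jacobi models over finite fields. In their Hecke algebras each double coset carries a space of intertwining operators. It is then not enough for an anti-involution to fix the double cosets: one has to choose representatives, and check that it acts trivially on each of these spaces. In $\cH^*$ each double coset carries the cohomology of a stabilizer, and the usual transposition fails this check. We replace it by an anti-involution that comes from the automorphism $z\mapsto 1/z$ of the projective line, and this one passes.

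The link between Hecke algebras and bundles on $\BP^1$ is not new. For sheaves it is the Radon transform, see \cite{La}. For split groups and complex coefficients, Braverman and Kazhdan \cite{BK} showed that the functions on bundles framed at two points form the regular $\cA$-bimodule, and they used a third point to produce central elements. Proposition \ref{prop:free} is an integral version of their theorem, and Theorem C is a derived version of their construction. A global argument for the commutativity of a different local Hecke algebra appears in \cite{BKPW}. The new point here is that the exchange of two points acts trivially in all cohomological degrees. We do not address the spectral description of $\cH^*$ conjectured in \cite{Z2}.

Section \ref{sec:review} recalls what we need about Hecke algebras. The anti-involution is constructed in Section \ref{sec:anti}, and Section \ref{sec:equal} proves Theorem A in positive characteristic. Section \ref{sec:change} proves Theorem B and completes the proof of Theorem A. Theorem C is proved in Section \ref{sec:centre}.

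\section{Review of Hecke algebras of unramified groups}\label{sec:review}

\subsection{Notation}
Except in Remark \ref{rmk:sharp}, $p$ is invertible in $\Lambda$. Unadorned tensor products are over $\Lambda$. Put $\Gamma=\sG(k)$, so that $K^+$ is the kernel of $K\to\Gamma$.

Fix a maximal split torus $\sS$ of $\sG$, its centralizer $\sT$, and a Borel subgroup over $k$ containing $\sT$. By a root we mean an absolute root of $(\sG,\sT)$. Let $X=X_*(\sS)$ and $X_\BQ=X\otimes_\BZ\BQ$, and let $X^+\subset X$ be the set of dominant elements. We write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive coroots. Only finitely many $\mu\in X^+$ lie below a given $\lambda$.

Lift $\sS$ to a split torus $\cS\subset\cG$. For $v\in X_\BQ$, let $\cP_v=\cM_v\cU_v$ be the parabolic subgroup of $\cG$ such that $\cM_v$ has the roots with $\pair{\alpha,v}=0$ and $\cU_v$ has the roots with $\pair{\alpha,v}>0$. Their groups of $k$-points are denoted by $P_v,M_v,U_v$. A tilde denotes a lift of a $k$-point of a smooth group scheme to an $\cO$-point. Fix a uniformizer $\varpi$ of $F$, and write $\varpi^\lambda=\lambda(\varpi)$ for $\lambda\in X$.

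Let $\varepsilon_v=|U_v|^{-1}\sum_{u\in U_v}u\in\Lambda\Gamma$. We will use the following result.

\begin{thm}[Howlett--Lehrer, {\cite[Theorem 2.4]{HL}}]\label{thm:HL}
Right multiplication by $\varepsilon_v$ is an isomorphism $\Lambda\Gamma\varepsilon_{-v}\to\Lambda\Gamma\varepsilon_v$ of $(\Lambda\Gamma,\Lambda M_v)$-bimodules.
\end{thm}

\subsection{The Hecke algebra of level one}
The Haar probability measure of a pro-$p$ subgroup of $G$ takes values in $\BZ[1/p]$ on compact open sets. Let $e$ be that of $K^+$. Let $\cA$ be the convolution algebra of compactly supported $\Lambda$-valued distributions on $G$ that are bi-invariant under $K^+$. It has the basis $ege$, for $g\in K^+\backslash G/K^+$, and it contains $\Lambda\Gamma$ through $\gamma\mapsto e\tilde\gamma$. Put $T_\lambda=e\varpi^\lambda e$ for $\lambda\in X$. The group $\Gamma\times\Gamma$ acts on $\cA$ by $(\gamma,\gamma')a=\gamma a\gamma'^{-1}$.

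\begin{lem}\label{lem:basis}
The basis of $\cA$ is the disjoint union of the orbits of the $T_\lambda$, for $\lambda\in X^+$. The stabilizer of $T_\lambda$ is
\[
\{(mu^-,mu): m\in M_\lambda,\ u^-\in U_{-\lambda},\ u\in U_\lambda\}.
\]
\end{lem}

\begin{proof}
The first assertion is the Cartan decomposition \cite[3.3.3]{Ti}. The stabilizer consists of the reductions of those pairs $(\varpi^\lambda g\varpi^{-\lambda},g)$ that lie in $K\times K$. Embed $\cG$ in $\GL_n$ so that $\varpi^\lambda=\operatorname{diag}(\varpi^{n_i})$. The entries of $\varpi^\lambda g\varpi^{-\lambda}$ are $\varpi^{n_i-n_j}g_{ij}$. Hence the two reductions lie in $P_{-\lambda}$ and $P_\lambda$, and they have the same Levi component. For the converse, take $g$ in $\cM_\lambda(\cO)$, in $\cU_\lambda(\cO)$, or in $\varpi^{-\lambda}\cU_{-\lambda}(\cO)\varpi^\lambda$.
\end{proof}

\subsection{The derived Hecke algebra}\label{sec:derived}
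The functor $V\mapsto V^{K^+}$ from smooth representations to left $\cA$-modules is exact. It is represented by $\Lambda[G/K^+]$, which is therefore projective, and it sends $\Lambda[G/K^+]$ to $\cA$. Fix a resolution $P_\bullet$ of the trivial module $\Lambda$ by finitely generated free $\Lambda\Gamma$-modules. Its compact induction from $K$ to $G$ is a projective resolution of $\Lambda[G/K]$. Taking $K^+$-invariants gives a free resolution
\[
Q=\cA\otimes_{\Lambda\Gamma}P_\bullet\longrightarrow N=\cA\otimes_{\Lambda\Gamma}\Lambda
\]
with the same complex of endomorphisms. Let $\cE=\End^\bullet_\cA(Q)$ be this differential graded algebra. Then
\begin{equation}\label{eq:ext}
\cH^*=H^*(\cE)=\Ext^*_\cA(N,N).
\end{equation}
In particular, $\cE$ and $\cH^*$ are determined by the pair $\Lambda\Gamma\subset\cA$. For an $\cA$-module $Y$, the complex $\Hom_\cA(Q,Y)$ computes $H^*(\Gamma,Y)$, and $\cE$ acts on it from the right.

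\section{Construction of an anti-involution}\label{sec:anti}

In this section and the next, $F=k((t))$, $\varpi=t$ and $\cG=\sG\times_k k[[t]]$. Thus $\Gamma$ is a subgroup of $K$.

\subsection{The problem}
By Lemma \ref{lem:basis}, the group $K\cap t^\lambda Kt^{-\lambda}$ is an extension of $M_\lambda$ by a pro-$p$ group. So the double coset of $t^\lambda$ contributes $H^*(M_\lambda,\Lambda)$ to $\cH^*$. For $\GL_n$, the transposition fixes $t^\lambda$, but it acts on this cohomology through the automorphism $m\mapsto{}^tm^{-1}$. Already for $n=1$ this is $-1$ on $H^1(k^\times,\Lambda)$. We need a symmetry that fixes both $t^\lambda$ and the elements of $M_\lambda$.

\subsection{The general strategy}
We use the Gelfand--Kazhdan argument in the following form; compare \cite[Corollary 3.4]{LZ}.

\begin{lem}\label{lem:GK}
Let $H$ be a graded algebra, and let $B$ be a graded module with two right actions of $H$, written $b\cdot h_0$ and $b\cdot h_\infty$, which commute in the graded sense. Let $s:B\to B$ satisfy $s(b\cdot h_0)=s(b)\cdot h_\infty$. If the first action is faithful and $s$ is the identity, then $H$ is graded commutative.
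\end{lem}

\begin{proof}
The two actions coincide. Hence, for homogeneous $h$ and $h'$,
\[
b\cdot(hh')_0=(b\cdot h_0)\cdot h'_\infty=(-1)^{|h||h'|}(b\cdot h'_\infty)\cdot h_0=(-1)^{|h||h'|}\,b\cdot(h'h)_0 .\qedhere
\]
\end{proof}

\subsection{Functions on bundles}
Let $\BA$ be the ring of adeles of $k(z)$, and put $\Delta=\sG(k(z))$. Identify the completions at $0,\infty,1$ with $F$ by $t=z$, $t=z^{-1}$ and $t=z-1$ respectively. For $\Sigma\subset\{0,\infty,1\}$, let $\BK_\Sigma$ be the group of integral points of $\sG(\BA)$ whose component at each $x\in\Sigma$ lies in $K^+$. Let $\cV_\Sigma$ be the module of finitely supported functions
\[
\BK_\Sigma\backslash\sG(\BA)/\Delta\longrightarrow\Lambda .
\]
Left translation at $x\in\Sigma$ gives an action of $\cA$ on $\cV_\Sigma$. We write $a_x$ for the action of $a\in\cA$, and $\Gamma_x$ for the copy of $\Gamma$ acting at $x$. The actions at different points commute.

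Suppose that $\Sigma$ is not empty. The group $\BK_\Sigma\cap g\Delta g^{-1}$ is finite and embeds in $K^+$, so it is a $p$-group. Let $[g]$ be its order times the characteristic function of $\BK_\Sigma g\Delta$. Equivalently, $[g]$ is the sum of the right $\Delta$-translates of the characteristic function of $\BK_\Sigma g$. The elements $[g]$ form a basis of $\cV_\Sigma$, and
\begin{equation}\label{eq:action}
(eg'e)_x[g]=\int_{K^+}[g'ug]\,du\qquad(g'\in G),
\end{equation}
where $g'$ and $u$ are placed at $x$, and $du$ has total mass one.

\begin{lem}\label{lem:acyclic}
If $\Sigma\ne\emptyset$ and $x\notin\Sigma$, then $H^*(\Gamma_x,\cV_{\Sigma\cup\{x\}})$ is $\cV_\Sigma$, placed in degree zero.
\end{lem}

\begin{proof}
The invariants are $\cV_\Sigma$ by definition. The group $\Gamma_x$ permutes the basis. The stabilizer of $[g]$ is the image of $\BK_\Sigma\cap g\Delta g^{-1}$, hence a $p$-group. The higher cohomology vanishes by Shapiro's lemma.
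\end{proof}

\subsection{Double cosets}
Write $\cV=\cV_{\{0,\infty\}}$. For $\lambda\in X$, let $\xi_\lambda\in\sG(\BA)$ be $z^\lambda$ at the place $0$ and $1$ elsewhere.

\begin{lem}\label{lem:cosets}
\begin{enumerate}
\item The $\xi_\lambda$, for $\lambda\in X^+$, are a set of representatives of $\BK_\emptyset\backslash\sG(\BA)/\Delta$.
\item The stabilizer of $[\xi_\lambda]\in\cV$ in $\Gamma_0\times\Gamma_\infty$ is
\[
\Theta_\lambda=\{(mu,mu'):m\in M_\lambda,\ u,u'\in U_\lambda\}.
\]
\item Let $\lambda,\mu\in X^+$. Suppose that $g\in Kt^\lambda K$, placed at $0$, lies in $\BK_\emptyset\xi_\mu\Delta$. Then $\mu\le\lambda$, and $\mu=\lambda$ if and only if $g\in Kt^\lambda\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The double cosets correspond to the generically trivial $\sG$-bundles on $\BP^1_k$. By the theorem of Grothendieck and Harder, a bundle that is trivial at a rational point comes from $\cO(1)$ through a cocharacter defined over $k$, which is unique up to $\Gamma$-conjugacy; see \cite{An}. Triviality at a rational point is automatic by Lang's theorem.

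(2) The stabilizer is the image of $\sG(k[z^{-1}])\cap z^{-\lambda}\sG(k[[z]])z^\lambda$ under
\[
\gamma\longmapsto\bigl((z^\lambda\gamma z^{-\lambda})(0),\ \gamma(\infty)\bigr).
\]
Use matrices as in Lemma \ref{lem:basis}. The entry $\gamma_{ij}$ vanishes if $n_i<n_j$, and it is constant if $n_i=n_j$. So the image lies in $\Theta_\lambda$. For $m\in M_\lambda$ and $u\in U_\lambda$, the elements $m$, $u$ and $z^{-\lambda}uz^\lambda$ map to $(m,m)$, $(1,u)$ and $(u,1)$.

(3) The hypothesis means that $g\in Kt^\mu\sG(k[t^{-1}])$. We use the following standard fact about the affine Grassmannian over $\bar k$ \cite[\S2.3]{Z1}. The $\sG(\bar k[[t]])$-orbit of $t^\lambda$ meets the $\sG(\bar k[t^{-1}])$-orbit of $t^\mu$ only if $\mu\le\lambda$, and for $\mu=\lambda$ the intersection is the $\sG(\bar k)$-orbit of $t^\lambda$. The latter is a flag variety, so its $k$-points form one $\Gamma$-orbit.
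\end{proof}

Taking $\lambda=0$ in (2), we see that
\begin{equation}\label{eq:diag}
\gamma_0[1]=(\gamma^{-1})_\infty[1]\qquad(\gamma\in\Gamma).
\end{equation}

\subsection{The regular bimodule}

\begin{prop}\label{prop:free}
The map $\cA\to\cV$, $a\mapsto a_0[1]$, is bijective.
\end{prop}

\begin{proof}
The map is $\Gamma\times\Gamma$-equivariant by \eqref{eq:diag}. For $\lambda\in X^+$, let $\cA^\lambda$ and $\cV^\lambda$ be the spans of the orbits of $T_\lambda$ and of $[\xi_\lambda]$. Then $\cA=\bigoplus\cA^\lambda$ and $\cV=\bigoplus\cV^\lambda$. By \eqref{eq:action},
\[
(T_\lambda)_0[1]=\int_{K^+}[t^\lambda u]\,du .
\]
Lemma \ref{lem:cosets}(3) shows that $\cA^\lambda$ maps into $\bigoplus_{\mu\le\lambda}\cV^\mu$. It suffices to prove that the component $\cA^\lambda\to\cV^\lambda$ is bijective.

By the same lemma, $u\in K^+$ contributes to this component exactly when $u\gamma\in t^{-\lambda}Kt^\lambda$ for some $\gamma\in\Gamma$. Such a $\gamma$ lies in $P_\lambda$ by Lemma \ref{lem:basis}, and $P_\lambda\subset t^{-\lambda}Kt^\lambda$. So the condition is $u\in K^+\cap t^{-\lambda}Kt^\lambda$. This subgroup has index $p^n$ in $K^+$ for some $n$. By Lemma \ref{lem:basis} again, the reduction of $t^\lambda ut^{-\lambda}$ defines a homomorphism from it onto $U_{-\lambda}$. Hence the $\cV^\lambda$-component of $(T_\lambda)_0[1]$ is
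\[
p^{-n}(\varepsilon_{-\lambda})_0[\xi_\lambda].
\]

The stabilizers computed in Lemmas \ref{lem:basis} and \ref{lem:cosets} give identifications
\[
\cA^\lambda=\Lambda\Gamma\varepsilon_{-\lambda}\otimes_{\Lambda M_\lambda}\varepsilon_\lambda\Lambda\Gamma,
\qquad
\cV^\lambda=\Lambda\Gamma\varepsilon_{\lambda}\otimes_{\Lambda M_\lambda}\varepsilon_\lambda\Lambda\Gamma,
\]
under which $T_\lambda=\varepsilon_{-\lambda}\otimes\varepsilon_\lambda$ and $[\xi_\lambda]=\varepsilon_\lambda\otimes\varepsilon_\lambda$. Our component becomes $a\otimes b\mapsto p^{-n}a\varepsilon_\lambda\otimes b$. It is bijective by Theorem \ref{thm:HL}.
\end{proof}

\subsection{The anti-involution}
Let $s$ be the automorphism $z\mapsto z^{-1}$ of $k(z)$. It acts on $\sG(\BA)$, preserves $\Delta$ and $\BK_{\{0,\infty\}}$, and exchanges the places $0$ and $\infty$ together with their coordinates. So it acts on $\cV$ by $s[g]=[s(g)]$, and
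\begin{equation}\label{eq:swap}
s\circ a_0=a_\infty\circ s\qquad(a\in\cA).
\end{equation}

\begin{lem}\label{lem:fixed}
We have $s[\xi_\lambda]=[\xi_\lambda]$ for all $\lambda\in X$.
\end{lem}

\begin{proof}
The adele $s(\xi_\lambda)$ is $z^{-\lambda}$ at $\infty$ and $1$ elsewhere. Multiply $\xi_\lambda$ on the right by the global element $z^{-\lambda}$. The product agrees with $s(\xi_\lambda)$ at $0$ and at $\infty$, and it is integral at all other places.
\end{proof}

\begin{cor}\label{cor:tau}
The formula $a_\infty[1]=\tau(a)_0[1]$ defines an anti-involution $\tau$ of $\cA$, and $\tau(\gamma)=\gamma^{-1}$ for $\gamma\in\Gamma$. Under the bijection of Proposition \ref{prop:free}, $a_0$ is left multiplication by $a$, and $a_\infty$ is right multiplication by $\tau(a)$.
\end{cor}

\begin{proof}
The map $\tau$ is well defined by Proposition \ref{prop:free}. The two actions commute, so $a_\infty b_0[1]=(b\,\tau(a))_0[1]$. This proves the last assertion, and shows that $\tau$ reverses products. Applying $s$ to the defining formula gives $\tau^2=1$. The value on $\Gamma$ is \eqref{eq:diag}.
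\end{proof}

For $\sG=\GL_1$ one finds $\tau(\gamma T_n)=\gamma^{-1}T_n$. So $\tau$ does not in general come from an anti-automorphism of the algebraic group.

\section{The commutativity theorem in positive characteristic}\label{sec:equal}

\begin{thm}\label{thm:equal}
For $F=k((t))$ and $\cG=\sG\times_kk[[t]]$, the algebra $\cH^*$ is graded commutative.
\end{thm}

\begin{rmk}\label{rmk:sharp}
Before the proof, we show that the hypotheses of Theorem A cannot be dropped. Let $K$ be any compact open subgroup of $G$. View a smooth homomorphism $\alpha:K\to\Lambda$ as an element of $\cH^1$ supported on the trivial double coset, and let $T\in\cH^0$ be the operator of $KgK$. The two products of $\alpha$ and $T$ are supported on $KgK$. There they are the homomorphisms $n\mapsto\alpha(n)$ and $n\mapsto\alpha(g^{-1}ng)$ of $K\cap gKg^{-1}$.

(1) Take $G=\SL_2(\BQ_3)$, $K=\SL_2(\BZ_3)$ and $\Lambda=\BF_3$. Let $\alpha\neq0$ factor through $\SL_2(\BF_3)$, and let $g=\operatorname{diag}(1/3,3)$. The two products differ at $n=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. So it is necessary to assume that $p$ is invertible.

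(2) Take $G=D^\times$ for the quaternion division algebra $D$ over $F$, and let $K$ be its group of units, which is a special maximal compact subgroup. Let $\Lambda=\BF_\ell$, where $\ell$ is an odd prime dividing $q+1$. Let $\alpha\ne0$ factor through $\BF_{q^2}^\times$, and let $g$ be a uniformizer of $D$. The two products are $\alpha$ and $q\alpha=-\alpha$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:equal}]
We verify the hypotheses of Lemma \ref{lem:GK}.

\medskip
Step (1), the module. For a non-empty $\Sigma\subset\{0,\infty,1\}$, put
\[
C_\Sigma=\Hom_{\cA^{\otimes\Sigma}}(Q^{\otimes\Sigma},\cV_\Sigma)=\Hom_{\Lambda\Gamma^\Sigma}(P_\bullet^{\otimes\Sigma},\cV_\Sigma),
\]
with the Koszul sign rule. This complex computes $H^*(\Gamma^\Sigma,\cV_\Sigma)$. The algebra $\cE$ acts on it from the right through each factor of $Q^{\otimes\Sigma}$, and these actions commute in the graded sense.

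Let $x\notin\Sigma$. By Lemma \ref{lem:acyclic}, the map
\begin{equation}\label{eq:res}
\cV_\Sigma\longrightarrow\Hom_{\cA}(Q,\cV_{\Sigma\cup\{x\}}),
\end{equation}
where $\cA$ acts at $x$, is a quasi-isomorphism of complexes of $\cA^{\otimes\Sigma}$-modules. Applying $\Hom_{\cA^{\otimes\Sigma}}(Q^{\otimes\Sigma},-)$ gives a quasi-isomorphism $C_\Sigma\to C_{\Sigma\cup\{x\}}$, which respects the actions of $\cE$ at the points of $\Sigma$. So all the $C_\Sigma$ have the same cohomology $B^*$. It carries three right actions $b\cdot h_x$ of $\cH^*$, for $x=0,\infty,1$, which commute in the graded sense. Let $\delta\in B^0$ be the characteristic function of $\BK_\emptyset\Delta$.

\medskip
Step (2), faithfulness. We show that for each $x\in\{0,\infty,1\}$ the map
\begin{equation}\label{eq:R}
R_x:\cH^*\longrightarrow B^*,\qquad h\longmapsto\delta\cdot h_x,
\end{equation}
is bijective. The substitutions $z\mapsto z^{-1}$ and $z\mapsto z-1$ reduce this to $x=0$. Compute $B^*$ as $\Ext^*_\cA(N,\cV_{\{0\}})$. Then $R_0$ is composition with the map
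\[
\phi:N\to\cV_{\{0\}},\qquad a\otimes1\mapsto a_0\delta .
\]
So it is enough to show that $\phi$ is an isomorphism.

We have $\cV_{\{0\}}=\cV^{\Gamma_\infty}$. Corollary \ref{cor:tau} identifies this with the invariants of $\cA$ under right multiplication by $\Gamma$. The element $\delta$ corresponds to $\sum_{\gamma\in\Gamma}\gamma$. Thus $\phi$ is the norm map from the coinvariants of $\cA$ to its invariants. By Lemma \ref{lem:basis}, right multiplication by $\Gamma$ permutes the basis of $\cA$, and the stabilizers are $p$-groups. Hence the norm map is bijective.

\medskip
Step (3), the action of $s$ on each double coset. Compute $B^*$ as $H^*(\Gamma\times\Gamma,\cV)$. The flip of $Q\otimes Q$ and the map $s:\cV\to\cV$ define an automorphism of $C_{\{0,\infty\}}$. We write $s$ for its effect on $B^*$. By \eqref{eq:swap},
\[
s(b\cdot h_0)=s(b)\cdot h_\infty .
\]
In terms of group cohomology, $s$ is induced by the flip of $\Gamma\times\Gamma$ and by $s:\cV\to\cV$.

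For $\lambda\in X^+$, let $j_\lambda:M_\lambda\to\Gamma\times\Gamma$ be the diagonal embedding, and let $c_\lambda:\cV\to\Lambda$ be the coefficient of $[\xi_\lambda]$. The pair $(j_\lambda,c_\lambda)$ induces a map
\[
\rho_\lambda:B^*\longrightarrow H^*(M_\lambda,\Lambda).
\]
By Lemma \ref{lem:cosets} and Shapiro's lemma, $B^*=\bigoplus_{\lambda\in X^+} H^*(\Theta_\lambda,\Lambda)$. The map $\rho_\lambda$ is the projection to the $\lambda$-th summand, followed by restriction to $j_\lambda(M_\lambda)$. The index of this subgroup in $\Theta_\lambda$ is a power of $p$, so the restriction is injective. Hence the $\rho_\lambda$ are jointly injective.

The flip fixes $j_\lambda(M_\lambda)$ pointwise. Also $c_\lambda\circ s=c_\lambda$, since $s$ permutes the basis of $\cV$ and fixes $[\xi_\lambda]$ by Lemma \ref{lem:fixed}. Therefore $\rho_\lambda\circ s=\rho_\lambda$ for all $\lambda$, and $s$ is the identity on $B^*$. Lemma \ref{lem:GK} now gives the theorem.
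\end{proof}

\section{Change of the local field}\label{sec:change}

We return to arbitrary $F$ and $\cG$. Let $(F',\cG')$ be a second pair with the same residue field $k$ and the same special fibre $\sG$. Its objects are marked with a prime.

\begin{thm}\label{thm:change}
There is an isomorphism of algebras $\cA\to\cA'$ that sends $\gamma_1T_\lambda\gamma_2$ to $\gamma_1T'_\lambda\gamma_2$ for all $\gamma_1,\gamma_2\in\Gamma$ and $\lambda\in X$. It induces isomorphisms $\cE\cong\cE'$ and $\cH^*\cong\cH'^*$.
\end{thm}

The idea is to multiply by $T_\mu$ in small steps along the segment from $0$ to $\mu$. Each step takes place in a finite reductive subgroup of $\Gamma$.

\subsection{The groups along a segment}
Choose a compatible system of roots $\varpi^{1/n}$, for $n\geq1$, and let $E$ be the field they generate over $F$. Its valuation ring $\cO_E$ has residue field $k$. We obtain a homomorphism $X_\BQ\to\cS(E)$, $y\mapsto\varpi^y$. Let $K_E^+$ be the kernel of $\cG(\cO_E)\to\Gamma$, and put
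\[
J_y=G\cap\varpi^yK_E^+\varpi^{-y}.
\]
This is a compact open pro-$p$ group, namely the pro-unipotent radical of a parahoric subgroup. Let $e_y$ be its Haar probability measure. Then $e_0=e$, and $e_\mu=\varpi^\mu e\varpi^{-\mu}$ for $\mu\in X$.

Every element of $K_E^+$ lies in each big cell $\cU_v\cP_{-v}$, with both components in $K_E^+$. Since the big cell is defined over $F$,
\begin{equation}\label{eq:iwahori}
J_y=(J_y\cap\cU_v(F))\,(J_y\cap\cP_{-v}(F))\qquad(v\in X_\BQ).
\end{equation}
In the same way, over an unramified extension that splits $\cG$, the analogue of $J_y$ is the product of the first congruence subgroup of the maximal torus and the root groups
\begin{equation}\label{eq:roots}
\{x_\alpha(c):\operatorname{val}(c)>\pair{\alpha,y}\}.
\end{equation}

Let $\cG^y\subset\cG$ be the connected reductive subgroup scheme that contains the centralizer of $\cS$ and has the roots $\alpha$ with $\pair{\alpha,y}\in\BZ$. Put $\Gamma^y=\cG^y(k)$. This subgroup of $\Gamma$ depends only on $\sG$ and on $y$ modulo $X$. Since $y$ defines a cocharacter of the adjoint group of $\cG^y$, conjugation by $\varpi^y$ preserves $\cG^y(F)$.

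We say that $y'$ is \emph{near} $y$ if, for every root $\alpha$, the closed interval with endpoints $\pair{\alpha,y}$ and $\pair{\alpha,y'}$ contains no integer other than possibly $\pair{\alpha,y}$. In that case $\cG^{y'}=\cG^y\cap\cM_{y-y'}$. It is a Levi factor of a parabolic subgroup of $\cG^y$ whose unipotent radical is $\cG^y\cap\cU_{y-y'}$. Put $U_{y,y'}=\Gamma^y\cap U_{y-y'}$.

\begin{lem}\label{lem:segment}
\begin{enumerate}
\item If $y$ lies on the segment from $y_1$ to $y_2$, then $e_{y_1}e_ye_{y_2}=e_{y_1}e_{y_2}$.
\item If $y'$ is near $y$, then $J_y\subset J_{y'}$. The elements $\varpi^y\tilde u\varpi^{-y}$, for $u\in U_{y,y'}$ and lifts $\tilde u\in(\cG^y\cap\cU_{y-y'})(\cO)$, represent $J_{y'}/J_y$.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are standard; for (1), compare \cite[I.3.1]{SS}. To prove (1), take $v=y_2-y_1$ in \eqref{eq:iwahori}. The first factor lies in $J_{y_1}$ and the second in $J_{y_2}$, and $e_y$ is the product of their Haar measures.

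For (2), replace $y$ by $y'$ in \eqref{eq:roots}. The condition changes only when $\pair{\alpha,y}\in\BZ$ and $\pair{\alpha,y-y'}>0$, and there it becomes $\operatorname{val}(c)\ge\pair{\alpha,y}$. Hence $J_y\subset J_{y'}$. Moreover, the reduction of $\varpi^{-y}g\varpi^y$ defines a homomorphism $J_{y'}\to U_{y,y'}$ with kernel $J_y$. The elements $\varpi^y\tilde u\varpi^{-y}$ lie in $J_{y'}$ and map to $u$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:change}}

Step (1), a linear bijection. By Lemma \ref{lem:basis}, there is a unique $\Gamma\times\Gamma$-equivariant linear bijection $\iota:\cA\to\cA'$ with $\iota(T_\lambda)=T'_\lambda$ for $\lambda\in X^+$. If $w\in\Gamma$ normalizes $\sS$, then $wT_\lambda w^{-1}=T_{w\lambda}$. So $\iota(T_\lambda)=T'_\lambda$ for all $\lambda\in X$. To see that $\iota$ is multiplicative, it suffices to write each product $\gamma_1T_\lambda\gamma_2\cdot T_\mu$ as a linear combination of elements $\gamma_3T_\nu\gamma_4$, by a formula that depends only on $\sG$.

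For $y\in X_\BQ$, $\gamma\in\Gamma$, $v\in y+X$ and $\eta\in\Gamma^y$, define a distribution on $G$ by
\[
\{\gamma,v,\eta\}_y=e_0\cdot\tilde\gamma\,\varpi^v\tilde\eta\,\varpi^{-y}\cdot e_y ,\qquad\tilde\gamma\in K,\quad\tilde\eta\in\cG^y(\cO).
\]
The middle element lies in $G$, because it equals $\tilde\gamma\varpi^{v-y}(\varpi^y\tilde\eta\varpi^{-y})$. The distribution does not depend on the lifts. In the next two steps, $y'$ is near $y$.

\medskip
Step (2), from $y'$ to $y$. Let $v\in y'+X$ and $\eta\in\Gamma^{y'}$. The lift $\tilde\eta\in\cG^{y'}(\cO)$ commutes with $\varpi^{y-y'}$. So Lemma \ref{lem:segment}(2) gives
\begin{equation}\label{eq:rule1}
\{\gamma,v,\eta\}_{y'}\,e_y=\frac1{|U_{y,y'}|}\sum_{u\in U_{y,y'}}\{\gamma,\ v+y-y',\ \eta u\}_y .
\end{equation}

\medskip
Step (3), from $y$ to $y'$. Let $v\in y+X$ and $\eta\in\Gamma^y$. Apply the Bruhat decomposition of $\Gamma^y$ to the parabolic subgroups $\Gamma^y\cap P_v$ and $\Gamma^y\cap P_{y-y'}$. It gives
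\[
\eta=u_1m_1w\,m\,u,
\]
where $u_1\in\Gamma^y\cap U_v$, $m_1\in\Gamma^y\cap M_v$, $m\in\Gamma^{y'}$, $u\in U_{y,y'}$, and $w\in\Gamma^y$ normalizes $\sS$. We make the same choice for $F$ and for $F'$. Lift each factor to the corresponding smooth subgroup scheme of $\cG^y$, and take the product of these lifts as $\tilde\eta$.

The element $\varpi^v\tilde u_1\varpi^{-v}$ lies in $G\cap K_E^+=K^+$. The element $\tilde m_1$ commutes with $\varpi^v$, and $\varpi^v\tilde w=\tilde w\varpi^{w^{-1}v}$. Here $w^{-1}v\in v+X$, because the absolute Weyl group of $\cG^y$ is generated by reflections in roots that are integral on $v$. Finally, $\tilde m$ commutes with $\varpi^{y'-y}$, and $\varpi^y\tilde u\varpi^{-y}\in J_{y'}$. Since $e_ye_{y'}=e_{y'}$, we obtain
\begin{equation}\label{eq:rule2}
\{\gamma,v,\eta\}_y\,e_{y'}=\{\gamma m_1w,\ w^{-1}v+y'-y,\ m\}_{y'} .
\end{equation}

\medskip
Step (4), the product. We may assume $\mu\ne0$. On the segment from $0$ to $\mu$, mark the endpoints and all points at which some root $\alpha$ with $\pair{\alpha,\mu}\ne0$ takes an integer value. Call them $y_0=0,y_2,\dots,y_{2r}=\mu$, in order. Let $y_{2i+1}$ be the midpoint of $y_{2i}$ and $y_{2i+2}$. It is near both of them. By Lemma \ref{lem:segment}(1),
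\[
\gamma_1T_\lambda\gamma_2\cdot T_\mu=\{\gamma_1,\lambda,\gamma_2\}_0\,e_\mu\,\varpi^\mu
=\{\gamma_1,\lambda,\gamma_2\}_0\,e_{y_1}e_{y_2}\cdots e_{y_{2r}}\,\varpi^\mu .
\]
Apply \eqref{eq:rule2} and \eqref{eq:rule1} alternately. The result is a $\BZ[1/p]$-linear combination of elements
\[
\{\gamma_3,\nu,\gamma_4\}_\mu\,\varpi^\mu=\gamma_3T_\nu\gamma_4 .
\]
The points $y_i$, and the data on the right sides of \eqref{eq:rule1} and \eqref{eq:rule2}, depend only on $\sG$. Hence $\iota$ is an isomorphism of algebras. It is the identity on $\Lambda\Gamma$, so the remaining assertions follow from Section \ref{sec:derived}. \qed

\subsection{The general case}

\begin{thm}\label{thm:main}
For every $F$ and $\cG$, the algebra $\cH^*$ is graded commutative.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:change} with $F'=k((t))$ and $\cG'=\sG\times_kk[[t]]$, and then Theorem \ref{thm:equal}.
\end{proof}

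\begin{rmk}
Consider the cohomology of an arithmetic locally symmetric space with coefficients in $\BZ/\ell^r$. The derived Hecke operators at different places commute in the graded sense \cite{V}. By Theorem \ref{thm:main}, the algebra generated by these operators at all places of hyperspecial level not dividing $\ell$ is graded commutative. No congruence condition on the places is needed.
\end{rmk}

\section{A theorem on the derived centre}\label{sec:centre}

Since $\cA$ is free over $\Lambda$, its Hochschild cohomology is
\[
\HH^*(\cA)=\Ext^*_{\cA\otimes\cA^{\mathrm{op}}}(\cA,\cA).
\]
Let $\zeta$ be a class of degree $d$. For each complex $Y$ of $\cA$-modules it gives a morphism $\zeta_Y=\zeta\otimes^{\mathrm L}_\cA Y:Y\to Y[d]$ in the derived category, which is natural in $Y$. By \eqref{eq:ext}, we obtain a homomorphism of graded algebras
\[
\chi:\HH^*(\cA)\longrightarrow\cH^*,\qquad\zeta\longmapsto\zeta_N .
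\]

\begin{thm}\label{thm:centre}
There is a homomorphism of graded algebras $\sigma:\cH^*\to\HH^*(\cA)$ such that $\chi\circ\sigma$ is the identity.
\end{thm}

\begin{proof}
By Theorem \ref{thm:change}, we may work in the setting of Section \ref{sec:equal}. Let $\mathcal D$ be the derived category of $\cA\otimes\cA$-modules, where the two factors act at $0$ and $\infty$. Then $B^d=\Hom_{\mathcal D}(N\otimes N,\cV[d])$. By Corollary \ref{cor:tau}, the isomorphism $1\otimes\tau$ turns $\cV$ into the regular bimodule. Hence
\[
\HH^d(\cA)=\Hom_{\mathcal D}(\cV,\cV[d]).
\]

\medskip
Step (1), the action of $\HH^*(\cA)$ on $\delta$. Let $\zeta\in\HH^d(\cA)$. Taking the tensor product with $\zeta$ over the first copy of $\cA$ gives a natural transformation from the identity of $\mathcal D$ to the shift $[d]$. Its value on $\cV$ is $\zeta$, and its value on $N\otimes N$ is $\chi(\zeta)\otimes1$. Naturality with respect to $\delta:N\otimes N\to\cV$ gives
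\begin{equation}\label{eq:natural}
\zeta\circ\delta=\delta\cdot\chi(\zeta)_0=R_0(\chi(\zeta)).
\end{equation}

\medskip
Step (2), the third point. Let $C=\Hom_\cA(Q,\cV_{\{0,\infty,1\}})$, where $\cA$ acts at the point $1$. By \eqref{eq:res}, $C$ is isomorphic to $\cV$ in $\mathcal D$. The right action of $\cE$ on $C$ commutes with $\cA\otimes\cA$. With the Koszul sign rule, it defines a graded anti-homomorphism
\[
\beta:\cH^*\longrightarrow\HH^*(\cA).
\]
By Theorem \ref{thm:equal}, $\beta$ is a homomorphism. We have $\Hom_{\cA\otimes\cA}(Q\otimes Q,C)=C_{\{0,\infty,1\}}$, and $\delta$ has degree zero. Therefore
\[
\beta(h)\circ\delta=\delta\cdot h_1=R_1(h).
\]
Comparing with \eqref{eq:natural}, we get $R_0\circ\chi\circ\beta=R_1$. The maps $R_0$ and $R_1$ of \eqref{eq:R} are bijective, so $\chi\circ\beta$ is an automorphism of the graded algebra $\cH^*$. Take $\sigma=\beta\circ(\chi\circ\beta)^{-1}$.
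\end{proof}

\end{document}
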